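\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,esint}
\newcommand\C{\mathbb C}
\newcommand\B{\mathbb B}
\newcommand\dd{\sqrt{-1}\partial\bar\partial}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Rm{\operatorname{Rm}}
\newcommand\OB{\operatorname{OB}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\e{\varepsilon}
\newcommand\vt{\vartheta}
\newcommand\cA{\mathcal A}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cR{\mathcal R}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Uniformization and orthogonal bisectional curvature]{Uniformization of K\"ahler manifolds with nonnegative orthogonal bisectional curvature}
\author{Claude}
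\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a complete noncompact K\"ahler manifold of dimension $n\ge2$ whose Ricci and orthogonal bisectional curvatures are nonnegative, the latter being positive at one point. We prove that $M$ is biholomorphic to $\C^n$ if and only if its K\"ahler form is exact, and if and only if the average of its scalar curvature over balls about one point decays like some negative power of the radius. No curvature bound and no volume growth condition are assumed. The theorem contains Yau's uniformization conjecture, of which it gives a new proof.
\end{abstract}

\maketitle

\section{Introduction}

A complete noncompact surface of positive curvature is conformal to the plane. Yau \cite{Y} conjectured that, in the same way, a complete noncompact K\"ahler manifold of positive bisectional curvature is biholomorphic to $\C^n$.

After the work of Mok-Siu-Yau \cite{MSY}, Mok \cite{M} and Shi \cite{Sh}, Chau-Tam \cite[Theorem 1.1]{CT} obtained this conclusion for bounded nonnegative bisectional curvature. They assumed uniform quadratic decay of the average scalar curvature, together with either maximal volume growth or positive curvature operator. Liu \cite{L2} removed the curvature bound in the case of maximal volume growth. Datar-Pingali-Seshadri \cite{DPS} treated surfaces of positive sectional curvature, and a recent preprint of OpenAI \cite{O} proves the conjecture in full.

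We study a weaker curvature condition. Write $\OB\ge0$ if $R(X,\bar X,Y,\bar Y)\ge0$ for all \emph{orthogonal} unit $(1,0)$-vectors $X,Y$, and define $\OB>0$ likewise. The conditions $\Ric\ge0$ and $\OB\ge0$ allow negative holomorphic sectional curvature \cite{NZ}. Under these conditions and maximal volume growth, Lee-Tam \cite{LT} showed that $M$ is a pseudoconvex domain in $\C^n$. Our main result makes no assumption on the volume. Here $R$ is the scalar curvature.

\begin{thm}\label{main}
Let $(M^n,g)$, $n\ge2$, be a complete noncompact K\"ahler manifold with $\Ric\ge0$ and $\OB\ge0$. Suppose $\OB>0$ at some point. Then the following are equivalent:
\begin{enumerate}
\item[(a)] $M$ is biholomorphic to $\C^n$;
\item[(b)] the K\"ahler form $\omega$ is exact;
\item[(c)] for some $p\in M$ and some $C,\delta>0$,
\begin{equation}\label{decay}
\fint_{B(p,r)}R\le Cr^{-\delta}\qquad\text{for all }r\ge1.
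\end{equation}
\end{enumerate}
\end{thm}

Compare the part of \cite[Theorem 1.1]{CT} which does not assume maximal volume growth. The curvature bound is removed, uniform quadratic decay is replaced by any power decay at one point, and positive curvature operator is replaced by $\Ric\ge0$ and $\OB>0$. The remaining decay condition is necessary for the conclusion.

Chen-Zhu \cite[Theorem 2]{CZ} proved that positive bisectional curvature implies \eqref{decay} with $\delta=1$. Hence we have the following, whose second case is the theorem of \cite{O}. We use no result of \cite{O}.

\begin{cor}
A complete noncompact K\"ahler manifold $M^n$, $n\ge2$, is biholomorphic to $\C^n$ if $\Ric\ge0$, $\OB>0$ and $H^2(M,\mathbb R)=0$, or if its bisectional curvature is positive.
\end{cor}

The theorem also applies to metrics which are not uniformly equivalent to any metric of positive bisectional curvature; see Remark \ref{example}. We have not been able to decide whether the curvature assumptions alone imply (b).

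The proof uses the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\partial_t\omega(t)=-\Ric(\omega(t)),\qquad\omega(0)=\omega,
\end{equation}
for which we prove:

\begin{thm}\label{flow}
Let $(M^n,g)$, $n\ge2$, be a complete noncompact K\"ahler manifold with $\Ric\ge0$, $\OB\ge0$ and \eqref{decay}. Then \eqref{krf} has a smooth complete solution on $M\times[0,\infty)$ with $\Ric\ge0$ and $\OB\ge0$. There is $N$ such that for large $t$:
\begin{enumerate}
\item[(i)] $B_t(p,t)\subset B_0(p,t^N)$;
\item[(ii)] $|\nabla^j\Rm|\le C_jt^{N(j+2)}$ on $B_t(p,t)$ for all $j\ge0$;
\item[(iii)] the injectivity radius of $g(t)$ is at least $t^{-N}$ on $B_t(p,t)$.
\end{enumerate}
\end{thm}

As in \cite{CT}, the flow gives holomorphic charts which exhaust $M$. Both \cite{CT} and \cite{O} control the charts by Harnack inequalities which need nonnegative bisectional curvature, and assemble them by complex dynamics. In the collapsed case we argue differently. Polynomial errors in $t$ are then negligible against the contraction of the charts. From this we show that the volume form has a log canonical property at infinity, and this forces the chart coordinates to have expansions in a \emph{fixed} system of holomorphic functions. Suitable $n$ of these functions give the biholomorphism.

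The paper is organized as follows. In \S2 we construct the flow. In \S3 we show that it contracts every direction, and in \S4 we derive an algebraic structure on $M$. In \S5 we prove that (c) implies (a), and in \S6 that (b) implies (c). That (a) implies (b) is clear.

\section{The K\"ahler-Ricci flow}

We write $\Delta=\tr\dd$, $R=\tr\Ric$ and $\Box=\partial_t-\Delta$. Let $P_\sigma$ be the heat semigroup of the initial metric, let $V(x,r)=\Vol B(x,r)$, and put
\[
w_\sigma=\int_0^\sigma P_sR\,ds .
\]
We use freely the standard consequences of $\Ric\ge0$: volume comparison, the mean value inequality, and the Harnack, gradient and heat kernel estimates of \cite{LY}.

\begin{lem}\label{green}
Let $M$ be complete and noncompact with $\Ric\ge0$, and let $a,b\ge0$.
\begin{enumerate}
\item[(i)] If $u\ge0$ and $\Delta u\le a-R$ on $B(x,5r)$, then $\int_0^rs\fint_{B(x,s)}R\,ds\le C(u(x)+ar^2)$.
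\item[(ii)] If this integral is at most $b+ar^2$ for all $r$, then $w_\sigma(x)\le C(b+a\sigma)$ for all $\sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
The Green function $G$ of $B(x,5r)$ with pole $x$ satisfies $\int G\le Cr^2$, and $G(z)\ge c\int_{d(x,z)}^rsV(x,s)^{-1}ds$ on $B(x,r)$; compare \cite{NST}. Since $\int GR\le u(x)+a\int G$, (i) follows. For (ii), integrate the Gaussian bound $P_\sigma R(x)\le C\sum_{j\ge0}e^{-c4^j}\fint_{B(x,2^j\sqrt\sigma)}R$.
\end{proof}

Assume now the hypotheses of Theorem \ref{flow}, with $\delta\le1$. By Ni-Tam \cite[Lemma 3.2 and Theorem 4.1]{NT}, a closed real $(1,1)$-form $\alpha_0$ with $\fint_{B(p,r)}|\alpha_0|=o(r^2)$ has a Hodge heat flow by closed forms $\alpha_\sigma$ with $|\alpha_\sigma|\le P_\sigma|\alpha_0|$. For $\alpha_0=\Ric$ we have $\tr\alpha_\sigma=P_\sigma R$ and $\partial_\sigma\alpha_\sigma=\dd\tr\alpha_\sigma$. Hence
\begin{equation}\label{hodge}
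\Ric+\dd w_\sigma\le(P_\sigma R)\,\omega .
\end{equation}

We need three local facts about solutions of \eqref{krf}. First, let $\beta$ be a closed real $(1,1)$-form with $\partial_t\beta=\dd\tr\beta$. Examples are $\Ric$, $\omega+t\Ric$, and $\dd\psi$ where $\Box\psi=0$. Its lowest eigenvalue satisfies, in an eigenframe and in the barrier sense,
\begin{equation}\label{eigen}
\Box\beta_1\ge R_{1\bar1}\beta_1+\sum_{k>1}R_{1\bar1k\bar k}(\beta_k-\beta_1).
\end{equation}
Second, Hamilton's ODE preserves the convex cones $\{\OB\ge0\}$ and $\{\OB\ge0,\ \Ric\ge0\}$ \cite{Ch,W}. In the latter cone, $R=0$ implies $\Rm=0$. So the distance $\ell$ of $\Rm$ to this cone satisfies
\begin{equation}\label{cone}
\Box\ell\le C|\Rm|\ell,\qquad \OB,\ \Ric\ge-C\ell,\qquad|\Rm|\le C(R^++\ell).
\end{equation}
Third, put $u_t(x,s)=\int_s^t(t-\sigma)R(x,\sigma)\,d\sigma$. Then $\omega(t)=\omega(s)-(t-s)\Ric(s)-\dd u_t$. Taking the trace with respect to $\omega(s)$ gives, with $s$ as the time variable,
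\begin{equation}\label{u}
\Delta u_t\le n-(t-s)R,\qquad\Box u_t\ge-n .
\end{equation}

We construct the flow by restarting it on shrinking balls, a scheme due to Hochard \cite{Ho} and Simon-Topping \cite{ST} and used in \cite{LT}. Lemma \ref{apriori} will take the place of their noncollapsing assumption.

Let $\rho$ be large. Constants below do not depend on $\rho$. By \eqref{decay} and the Harnack inequality there is $\e=C_0\rho^{-\delta}$ such that for $x\in B(p,\rho)$,
\begin{equation}\label{static}
P_\sigma R(x)\le\e(\rho^2/\sigma)^n\quad(\sigma\le4\rho^2),\qquad\fint_{B(x,r)}R\le\e\quad(r\ge\rho).
\end{equation}
For $0<t\le T=\rho^{\delta/2}$ put
\[
\vt=(\e t)^{1/(8n)},\qquad\lambda=\rho\vt^2/t,\qquad\mu=(\vt\lambda)^{-1},\qquad Y=\rho^2(\rho^2/t)^n .
\]
Then $\vt(T)\to0$ as $\rho\to\infty$, $\int_0^t\lambda=4n\rho\vt^2$, $\lambda\ge1$, $t\lambda^2\gg\vt^{-1}$, and $\lambda^{-1}\ll\mu\ll\rho\vt^2$. The letter $E$ denotes a function $C\vt^{-N}$, where $C$ and $N$ may change from line to line. Such functions bound all fixed powers of $\rho$ and $1/t$. A quantity which is $O(\vt^N)$ for every $N$ is called \emph{negligible}.

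Define $t_j$ for $j\le0$ by $t_0=T$ and $\int_{t_{j-1}}^{t_j}\lambda^2=1$. With $C_1=C_1(n)$ large, let
\[
r(t)=\rho-C_1\int_0^t\lambda-2\sum_{t_j<t}\mu(t_j).
\]
Comparing the sum with $\int\mu\lambda^2$, we get
\begin{equation}\label{radius}
r(t)\ge\rho-C\rho\vt(t),\qquad r(t)-r(2t)\ge c\rho\vt(t).
\end{equation}
Let $D_t=(1+d_t(p,\cdot)^2)^{1/2}$ and $U_t=\{D_t\le r(t)\}$. A \emph{solution up to time $S\le T$} is a pair $(g(t),\psi)$ with the following properties. It is smooth on finitely many cylinders $W_k\times[0,s_k]$ with $W_k$ open. For $t\le S$ the set $U_t\times[0,t]$ is compact and lies in one of them. The metric solves \eqref{krf}, $\Box\psi=0$, $\psi(0)=-w_{\rho^2}$, and
\begin{equation}\label{hyp}
|\Rm|\le\lambda^2,\qquad|\psi|\le Y\qquad\text{on }U_t .
\end{equation}
The usual distance distortion and Laplacian comparison estimates give $\partial_tD_t\ge-C\lambda$ and $\Delta D_t\le C\lambda$ in the barrier sense. In particular the sets $U_t$ decrease.

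Call a left continuous function $\hat r$ on $[s_0,s_1]\subset[0,S]$ \emph{admissible} if $\rho/2\le\hat r\le r$ and $\hat r+C_1\int\lambda$ is nonincreasing. Put $\Theta=\exp(\lambda(D_t-\hat r))$. Note that $\Theta$ increases if $\hat r$ is made smaller, and that $E\Theta$ is negligible where $D_t\le\hat r-\mu/2$.

\begin{lem}\label{mp}
Let $f\le E$ be continuous on $\{s_0\le t\le s_1,\ D_t\le\hat r(t)\}$. Suppose $\Box f\le C(n)|\Rm|f+E\Theta$ in the barrier sense where $f>0$. Suppose that at time $s_0$ we have $f\le E\Theta$ if $s_0>0$, and $f\le0$ if $s_0=0$. Then $f\le E\Theta$.
\end{lem}
\begin{proof}
Since $\lambda'\le0$ and $E'/E\ge-\lambda^2$, we have $\Box(E\Theta)\ge(C_1-C)\lambda^2E\Theta$. The jumps of $\Theta$ in time are upward, and $\Theta=1$ on the lateral boundary. Hence $e^{-Kt}(f-E\Theta)$ has no positive maximum if $K>C(n)\sup|\Rm|$.
\end{proof}

\begin{lem}\label{apriori}
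For a solution up to time $S$ and $t\le S$, the function $\ell$ is negligible on $\{D_t\le r(t)-\mu(t)\}$, and there $|\Rm|\le C\vt^4\lambda^2$ and $|\psi|\le C\e Y$.
\end{lem}
\begin{proof}
\emph{Step 1.} Interior estimates, applied after pulling back by the exponential map, give $|\nabla\psi|+|\nabla^2\psi|\le E$ within the admissible radius $r_0=r-1/\lambda$. By \eqref{cone} and Lemma \ref{mp}, $\ell\le E\Theta$. The form
\[
\beta=\e(\omega(t)+t\Ric)-\Ric+\dd\psi
\]
is nonnegative at $t=0$ by \eqref{hodge} and \eqref{static}. By \eqref{eigen} and Lemma \ref{mp}, $\beta\ge-E\Theta\,\omega(t)$. Since $\e t\le1/2$ and $\Ric\ge-C\ell$, it follows that within radius $r_0$,
\begin{equation}\label{ricpsi}
|\Ric|^2\le C|\dd\psi|^2+C\e^2+E\Theta .
\end{equation}
Also, $D_t(x)$ increases only by a negligible amount as long as $D_t(x)\le r(t)-\mu(t)$.

\emph{Step 2.} Fix $t\le S/2$, let $s$ be the time variable, and put $d=\rho\vt(t)^4\ge\sqrt t$. Write $\psi=\psi_1+\psi_2$, where $\Box\psi_2=0$, $\psi_2(0)=w_t-w_{\rho^2}$ and $|\psi_2|\le\e Y(t)$. Such a $\psi_2$ is obtained by solving Dirichlet problems on successive cylinders. The first two derivatives of $\psi_1$ and $\psi_2$ are again bounded by $E$.

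On $[0,t]$ we use the radius $r_1(s)=r(t)-C_2\rho\vt(t)^2-C_1\int_0^s\lambda$, with $C_2$ large. If $D_s(x)\le r_1(s)$, then $D_0(x)\le r_1(0)$. By Step 1, $B_0(x,5d)$ then stays in the region where $\ell$ is negligible up to time $t$. On these balls the function
\[
v=2+(u_t+ns)/t
\]
is defined and $v\ge1$. By \eqref{u}, $\Box v\ge0$, and $\Delta v\le n/t-R$ at $s=0$. Moreover $v=n+2$ at $s=t$.

Consider $s=0$. By \eqref{static}, $P_\sigma R\le t^{-1}(d^2/\sigma)^n$ for $\sigma\le4\rho^2$, and $\fint_{B(x,a)}R\le C/t$ for all radii $a\ge d$. Use Lemma \ref{green}(i) for the smaller radii, and then Lemma \ref{green}(ii). This gives
\[
w_\sigma\le C(v+\sigma/t),\qquad\sigma P_\sigma R\le Cw_{2\sigma}\le C(v+\sigma/t).
\]
Hence $|\psi_1|\le Cv$ at $s=0$. Since $|\nabla P_\sigma R|\le C\sigma^{-1/2}P_{2\sigma}R$, we also have
\[
|\nabla\psi_2|\le C\int_t^{d^2}\frac{v+\sigma/t}{\sigma^{3/2}}\,d\sigma+\frac Ct\int_{d^2}^\infty\Big(\frac{d^2}\sigma\Big)^n\frac{d\sigma}{\sqrt\sigma}\le C\Big(\frac v{\sqrt t}+\frac dt\Big)
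\]
at $s=0$. Now $\Box|\nabla\psi_i|^2=-|\nabla\nabla\psi_i|^2-|\dd\psi_i|^2$, so $|\nabla\psi_2|$ is a subsolution of the heat equation. Since $v$ is a supersolution, Lemma \ref{mp} propagates both inequalities up to an error $E\Theta$. At time $t$ we obtain
\begin{equation}\label{half}
|\psi_1|\le C,\qquad|\nabla\psi_2|\le Cd/t\qquad\text{where }D_t\le r(t)-C_3\rho\vt(t)^2 .
\end{equation}

\emph{Step 3.} On $[t,2t]$ we use $r_2(s)=\min\{r_0(s),\ r(t)-C_3\rho\vt(t)^2-C_1\int_t^s\lambda\}$. By \eqref{radius}, $r_2(2t)=r_0(2t)$. With $\sigma=s-t$, let
\[
f=\sigma^2R+C_4t(\sigma|\nabla\psi_1|^2+\psi_1^2)+C_4t^2|\nabla\psi_2|^2-C_5(d^2+\sigma).
\]
Since $\Box R=|\Ric|^2$ and $2\sigma R\le n+\sigma^2|\Ric|^2$,
\[
\Box f\le n+2\sigma^2|\Ric|^2-C_4\sigma^2\big(|\dd\psi_1|^2+|\dd\psi_2|^2\big)-C_5 .
\]
Choose $C_4$ and then $C_5$ large. Then $\Box f\le E\Theta$ by \eqref{ricpsi}, and $f\le0$ at $s=t$ by \eqref{half}. Apply Lemma \ref{mp} to $f$ and to $\pm\psi_1-C$. At time $2t$ and within radius $r-\mu$, this gives $R\le Cd^2/t^2\le C\vt^4\lambda^2$ and $|\psi|\le C+\e Y(t)\le C\e Y(2t)$. The lemma follows from \eqref{cone}.
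\end{proof}

\begin{proof}[Proof of Theorem \ref{flow}]
We use the following form of short time existence. If $|\nabla^j\Rm|\le A_j$ on a relatively compact ball $B(p,a+3)$, then \eqref{krf} has a solution on $B(p,a)\times[0,c]$ with $|\Rm|\le C$, where $c,C$ depend only on $n$ and the $A_j$. Indeed, take a cutoff function $\chi$ with bounded gradient, equal to $1$ on $B(p,a+1)$ and supported in $B(p,a+2)$. On the fixed metric solve
\[
(\partial_t-\Delta)\phi=\chi\Big(\log\frac{(\omega-t\Ric+\dd\phi)^n}{\omega^n}-\Delta\phi\Big)
\]
with zero initial and boundary values. The bracket is $O(t)+O(|\dd\phi|^2)$, so the contraction principle applies in the parabolic $C^{2,\alpha}$ norm on the support of $\chi$. Only the maximum principle and interior Schauder estimates are used, so the injectivity radius plays no role. Where $\chi=1$, the form $\omega-t\Ric+\dd\phi$ solves \eqref{krf} and higher estimates follow.

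In particular there is a solution up to time $t_j$ for very negative $j$. Suppose there is one up to time $t_j$. Fix a small $\eta=\eta(n)$. By Lemma \ref{apriori} and Shi's derivative estimates, we can restart the flow at scale $(\eta\lambda)^{-1}$ on $\{D_{t_j}<r(t_j)-\frac32\mu(t_j)\}$. It lives for a time $c(\eta\lambda)^{-2}\ge t_{j+1}-t_j$, with $|\Rm|\le C\eta^2\lambda^2$. Continue $\psi$ by solving a Dirichlet problem with boundary values $\psi(t_j)$. Then \eqref{hyp} holds up to time $t_{j+1}$, and the sets $U_t$ remain compact by the distance distortion estimate. By induction there is a solution up to time $T$.

Take $\rho=4^k$. By Lemma \ref{apriori}, the metric constructed for $\rho$ satisfies the curvature bound \eqref{hyp} for $\rho/4$. The same induction, in which only $\psi$ has to be constructed, shows that it is part of a solution for $\rho/4$. Repeating this, it satisfies Lemma \ref{apriori} for all $\rho'=4^i$ with $i_0\le i\le k$. For fixed $\rho'$, apply \eqref{ricpsi} and Lemma \ref{mp} to $R+C|\nabla\psi|^2-C(\rho')(1+t)$. This bounds the curvature within radius $\rho'/2$ down to $t=0$, independently of $k$. Hence a subsequence converges smoothly on compact subsets of $M\times[0,\infty)$. The limit has $\ell=0$, and it is complete because the distance estimates pass to the limit. Taking $\rho'$ comparable to $(4t)^{2/\delta}$ gives (i) and (ii).

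For (iii), note that now $u=u_{2t}\ge0$ on $M$. If $u(\cdot,0)\ge2(n+1)t$ on $B_0(p,\rho')$, then Lemma \ref{mp} applies to $2(n+1)t-u-ns$. This is impossible, because that function equals $2t$ at $(p,2t)$. So $u(z,0)\le Ct$ for some $z\in B_0(p,\rho')$. Since $\Delta u\le n$, the mean of $u(\cdot,0)$ over $B_0(z,\sqrt t)$ is at most $Ct$. As $\log(\omega^n/\omega(t)^n)\le u(\cdot,0)/t$, we have $\omega(t)^n\ge c\,\omega^n$ on half of this ball. Thus $\Vol_tB_t(p,2\rho')\ge t^{-C}$. Now (iii) follows from (ii), volume comparison and \cite{CGT}.
\end{proof}

\section{Asymptotic behavior of the flow (I)}

We first dispose of maximal volume growth. This case is a combination of known results.

\begin{prop}\label{maxvol}
A complete K\"ahler manifold with $\Ric\ge0$, $\OB\ge0$ and maximal volume growth is biholomorphic to $\C^n$.
\end{prop}
\begin{proof}
By \cite[Theorem 1.2(II)]{LT} and rescaling, \eqref{krf} has a complete solution for all $t>0$ with $\Ric\ge0$, $|\Rm|\le a/t$ and injectivity radius at least $\sqrt{t/a}$. The proof of \cite[Corollary 2.2]{CT} uses only these properties. It exhibits $M$ as an increasing union of holomorphic balls whose transition maps satisfy $|F_j(z)|\le|z|/2$ and $\|F_j'(0)^{-1}\|\le C$. By Forn\ae ss-Stens\o nes \cite{FS}, such a union is biholomorphic to the basin of attraction of a sequence of automorphisms $G_j$ of $\C^n$ with $A|z|\le|G_j(z)|\le B|z|$ on a fixed ball, where $0<A<B<1$. Every such basin is biholomorphic to $\C^n$ by the theorem of Bera-Verma \cite{BV}.
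\end{proof}

Let $M$ satisfy the hypotheses of Theorem \ref{main} and (c), and let $g(t)$ be given by Theorem \ref{flow}. By the strong maximum principle, $\OB>0$ for $t>0$. Then $R>0$, and \eqref{eigen} shows that $\Ric>0$. We replace $g(t)$ by $g(t+1)$, which preserves (i)--(iii). We will not need \eqref{decay} again. By Proposition \ref{maxvol}, \emph{we may assume until the end of \S5 that $g=g(0)$ has $\OB>0$ and $\Ric>0$, and does not have maximal volume growth.} Unless stated otherwise, norms and volumes refer to $g$. Put
\[
F_t=\log\frac{\omega^n}{\omega(t)^n}=\int_0^tR(\cdot,s)\,ds,\qquad h=h(t)=F_t(p).
\]
Since $0\le u_t(\cdot,0)\le tF_t$, \eqref{u} and Lemma \ref{green} give
\begin{equation}\label{wF}
w_t\le C(F_t+1).
\end{equation}

Let $\cH_m$ be the space of $L^2$ holomorphic sections of $K_M^{-m}$. Since $\Ric>0$, H\"ormander's estimate on complete K\"ahler manifolds \cite{D2} shows that for large $m$, the space $\cH_m$ realizes all jets of order at most $cm$ at $p$, and all pairs of values at two given points. The idea of bounding the volume from below by counting holomorphic objects comes from \cite{L1}.

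\begin{lem}\label{superlog}
$w_t(p)/\log t\to\infty$ as $t\to\infty$.
\end{lem}
\begin{proof}
Suppose not. Let $r_j=4^j$ and $\kappa_j=w_{64r_j^2}(p)-w_{32r_j^2}(p)$. Then $\sum_{j\le J}\kappa_j\le CJ$ for infinitely many $J$. By the Harnack inequality, $r_j^2P_\sigma R\le C\kappa_j$ on $B(p,4r_j)$ for $r_j^2\le\sigma\le16r_j^2$.

Fix a large $m$ and a subspace of $\cH_m$ of finite dimension $N\ge cm^n$. On it let $I_j$ and $I_j'$ be the Hermitian forms given by integrating $|s|^2\exp(-mw_{r_j^2})$ over $B(p,r_j)$ and $B(p,4r_j)$. Then $I_j\le I_j'\le e^{Cm\kappa_j}I_{j+1}$, and the $I_j$ are bounded. Hence there is $\Lambda\ge1$, independent of $m$, such that for infinitely many $j$,
\[
\kappa_j\le\Lambda,\qquad\det I_j'\le e^{\Lambda mN}\det I_j .
\]
Fix such a $j\ge m$ and put $r=r_j$. We have $I_j'\le e^{2\Lambda m}I_j$ on a subspace of dimension at least $N/2$. For $s$ in this subspace let
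\[
f_s=|s|^2\exp\big(-mw_{r^2}-\Lambda m\,d(p,\cdot)^2/r^2\big).
\]
At least half of $\int_{B(p,4r)}f_s$ comes from $B(p,2r)$. Since $\Delta\log|s|^2\ge-mR$ and $\Delta w_\sigma=P_\sigma R-R$, we have $\Delta\log f_s\ge-Cm/r^2$ on $B(p,4r)$. So if $\int_{B(p,4r)}f_s=1$, then $f_s(x)\le C/V(x,r/\sqrt m)$ on $B(p,2r)$. The same bound holds for the sum of the $f_s$ over an orthonormal basis, since all but one of the basis elements may be taken to vanish at $x$. Integrating, we get
\[
\int_{B(p,2r)}\frac{a^{2n}}{V(x,ar)}\,dV(x)\ge c
\]
for $a=m^{-1/2}$, with $c$ independent of $m$. By volume comparison this holds for all $a\in[m^{-1/2},1]$.

Let $m\to\infty$ and pass to a tangent cone at infinity, with renormalized limit measure $\nu$. Then let $a\to0$. We find a set of positive $\nu$-measure on which $\nu(B(x,a))\le Ca^{2n}$ for all $a\le1$. This set has positive $2n$-dimensional Hausdorff measure. But a collapsed limit has Hausdorff dimension at most $2n-1$ \cite[Theorem 3.1]{CC}, a contradiction.
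\end{proof}

By \eqref{wF} and the Harnack inequality, $F_t/\log t\to\infty$ uniformly on compact sets. We write $a_t\preceq b_t$ if $a_t\le e^{o(h)}b_t$ as $t\to\infty$, and $a_t\asymp b_t$ if also $b_t\preceq a_t$. Thus $t^C\asymp1$.

By Theorem \ref{flow} and \cite[Proposition 1.2]{TY} (see also \cite[Proposition 2.1]{CT}), each point of $B_t(p,t/2)$ is the center of a holomorphic embedding $\Phi$ of the unit ball $\B\subset\C^n$ such that $t^{N'}\Phi^*g(t)$ is uniformly equivalent to the Euclidean metric and equal to it at $0$. Here $N'$ is a fixed large number. Let $\Omega_t$ be the image of such an embedding centered at $p$, and let $\zeta_t:\Omega_t\to\B$ be the inverse map. Writing $|d\zeta|^2$ for Lebesgue measure in the chart, we have
\begin{equation}\label{vol}
dV\asymp e^{F_t}|d\zeta|^2\ge|d\zeta|^2\quad\text{on }\Omega_t,\qquad\Vol(\Omega_t)\preceq1 .
\end{equation}
For $b>0$ let $\Omega_t(b)=\{|\zeta_t|\le e^{-bh}\}$.

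The next proposition compares the rates of contraction in different directions. For positive bisectional curvature, such a comparison and the use of $h$ as a clock also appear in \cite{O}. Our proof uses only the conormal bundle of a disc, which is why $\OB>0$ is enough.

\begin{prop}\label{contract}
For every compact $K\subset M$, the function $F_t-h$ is bounded on $K$ uniformly in $t$, and there is $c_K\in(0,1)$ with $K\subset\Omega_t(c_K)$ for large $t$.
\end{prop}
\begin{proof}
We may assume that $K$ is a closed ball about $p$. Let $K'$ be a larger one. For $x\in K$, let $e^{-\sigma_1}\le\dots\le e^{-\sigma_n}\le1$ be the eigenvalues of $g(t)$ with respect to $g$. Take a chart $(z_1,\dots,z_n)$ centered at $x$ as above whose axes are the eigendirections. Let $\gamma$ be the $z_1$-disc and $\xi=dz_n$. Then $|\xi|\le|\xi|_{g(t)}\le t^C$, and up to errors $O(\log t)$,
\[
\log|\xi(x)|^2=-\sigma_n,\qquad\log|\gamma'(0)|^2=\sigma_1 .
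\]
Since $\xi(\gamma')=0$, the vector dual to $\xi$ is orthogonal to $\gamma'$. So along the disc $\dd\log|\xi|^2\ge c\,\gamma^*(1_{K'}\omega)$.

Let $G_x\le0$ be a cutoff of the logarithm of the squared distance to $x$ in fixed local coordinates, so that $\dd G_x\ge-C1_{K'}\omega$. For small $c'>0$, the function $\log|\xi|^2+c'(G_x\circ\gamma-\log|z_1|^2)$ is subharmonic on the disc. The maximum principle gives $-\sigma_n+c'\sigma_1\le C\log t$. As $\sigma_1\ge F_t/n$, we get $g(t)\le t^Ce^{-cF_t}g$ on $K$.

Hence the $g(t)$-diameter of $K$ decays faster than any power of $t$. Since $|\nabla R|\le t^C$, the integral $\int^\infty\sup_K|R(\cdot,t)-R(p,t)|\,dt$ converges. So $F_t-h$ is bounded on $K$, and the proposition follows.
\end{proof}

Let $K_0=\overline{B(p,1)}$ and $c_0=c_{K_0}$. We close this section with two facts about holomorphic maps.

\begin{lem}\label{elem}
There are $C_n,\alpha>0$, depending only on $n$, such that for small $a>0$:
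\begin{enumerate}
\item[(i)] If $G:\{|z|\le a\}\to\C^n$ is holomorphic, $|G|\le1/a$ and $|\det G'(0)|\ge a$, then $G$ is injective on $\{|z|\le a^{C_n}\}$, and the image of $G$ contains the ball of radius $a^{C_n}$ about $G(0)$.
\item[(ii)] Let $f\ne0$ be holomorphic on $\B$ and $S(r)=\sup_{|z|\le r}|f|$. If $S(\sqrt a)\le a^{-k}S(a)$ with $k\ge1$, then $\fint_{|z|\le a}(S(a)/|f|)^{\alpha/k}\le C_n$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from Cauchy's estimates and the inverse function theorem. In (ii), the three circles theorem gives $S(2a)\le4^kS(a)$. So $k^{-1}\log(|f(az)|/S(a))$ lies in a fixed compact family of plurisubharmonic functions on $\{|z|<2\}$. Such a family is uniformly exponentially integrable on $\B$.
\end{proof}

Let $\theta>0$ be fixed, or vary in a compact subset of $(0,\infty)$, and let $h(t')=(1+\theta)h(t)$. Since $g(t')\le g(t)$, the map $\zeta_{t'}\circ\zeta_t^{-1}$ is defined on a ball of radius $\asymp1$. Its Jacobian at $0$ has modulus $\asymp e^{-\theta h/2}$. By Lemma \ref{elem}(i), for each $b>0$ and large $t$,
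\begin{equation}\label{trans}
|\zeta_{t'}|\preceq|\zeta_t|\ \text{ on }\Omega_t(b),\qquad\{|\zeta_{t'}|\le e^{-C_n\theta h(t)}\}\subset\Omega_t .
\end{equation}

\section{Asymptotic behavior of the flow (II)}

We now show that the charts are essentially algebraic. The use of Siegel's argument for this purpose goes back to Mok \cite{M} and Demailly \cite{D1}.

For a holomorphic section $s$ of $K_M^{-m}$, let $s^t$ be its coefficient in the chart $\zeta_t$. Let $\cA_m$ be the space of sections with $|s^t|\preceq1$ on every compact subset of $\B$. By \eqref{vol}, $\cH_m\subset\cA_m$. By Proposition \ref{contract},
\begin{equation}\label{size}
|s^t|\asymp e^{-mh/2}|s|\quad\text{on compact subsets of }M .
\end{equation}
By the Schwarz lemma, a nonzero $s\in\cA_m$ therefore vanishes at $p$ to order at most $m/(2c_0)$. Hence $\dim\cA_m\le Cm^n$.

Let $\cK$ be the field of quotients $s'/s''$ with $s',s''\in\cA_m$ for some $m$. Choose $s_0,\dots,s_n\in\cH_{m_0}$ such that $s_0(p)\ne0$ and $y_i=s_i/s_0$ are coordinates at $p$. If $k$ elements of $\cK$ are linearly independent over $\C(y)$, then $\dim\cA_{m_0D+m'}\ge kD^n/n!$ for some $m'$ and all $D$. So $\cK$ is finite over $\C(y)$, and $\cK=\C(y,f)$ for some $f$ of the form $s/s_0^j$. Let $P(y,f)=0$ be the irreducible relation.

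The Wronskian $J=s_0^{n+1}dy_1\wedge\dots\wedge dy_n$ lies in $\cA_{(n+1)m_0-1}$. Let $A(y)\ne0$ be a polynomial divisible by the leading coefficient and the discriminant of $P$, and by the constant term of the irreducible equation of $J^{m_0}/s_0^{(n+1)m_0-1}$. Put
\[
X=\{P=0,\ A\ne0\}\subset\C^{n+1},\qquad M^\circ=\{s_0\ne0,\ A(y)\ne0\}\subset M .
\]
Then $X$ is a connected smooth affine variety, finite and \'etale over $\{A\ne0\}$, with function field $\cK$. The map $(y,f):M^\circ\to X$ is a local biholomorphism because $J\ne0$ on $M^\circ$. It is injective because $\cK$ separates points. We regard $M^\circ$ as an open subset of $X$.

\begin{lem}\label{lift}
Let $K\subset M^\circ$ be compact. There are $\e>0$ and, for large $t$, polynomials $A_t(y)$ of bounded degree and of norm $1$ with the following property. Any path in $X$ which starts in $K$, and along which $|y|\le e^{\e h}$ and $|A_t(y)|\ge e^{-\e h}$, lies in $M^\circ\cap\Omega_t(c_K/5)$. Along it $|s_0^t|\ge e^{-(m_0+1)h}$.
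\end{lem}
\begin{proof}
Put $z_0=s_0^t$ and $z_i=\zeta_{t,i}$ for $1\le i\le n$. Choose an integer $k\ge4(m_0+2)/c_K$, and put $q=k^n$ and $D=q(m_0+1)+1$. Fix $i\ge0$. By counting dimensions, there are polynomials $a_0,\dots,a_q$ of degree at most $D$ with $\max\|a_j\|=1$ such that $z_0^D\sum_ja_j(y)z_i^j$ vanishes to order $kD$ at $p$. By the Schwarz lemma,
\begin{equation}\label{siegel}
\Big|\sum_ja_j(y)z_i^j\Big|\preceq e^{-Dh}\quad\text{where }\max_{l\ge1}|z_l|\le e^{-c_Kh/4},\ \ |z_0|\ge e^{-(m_0+1)h}.
\end{equation}
The functions $b\mapsto h^{-1}\log\|a_j\|-jb$ have distinct integer slopes. So we can choose $b_i$, with $b_0\in[m_0,m_0+1]$ and $b_i\in[c_K/4,c_K/2]$ for $i\ge1$, at which one of these functions exceeds all the others by a fixed positive amount. Call the corresponding $a_j$ dominant. Let $A_t$ be the normalized product of the dominant polynomials for $i=0,\dots,n$.

Let $\e$ be small. Suppose that $|y|\le e^{\e h}$, $|A_t(y)|\ge e^{-\e h}$ and $|z_i|=e^{-b_ih}$. Then the dominant term in \eqref{siegel} is more than twice the sum of the others, and it is at least $e^{-(D-1/2)h}$. This contradicts \eqref{siegel}. Hence the path does not meet the boundary of the compact set
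\[
Z=\{|z_0|\ge e^{-b_0h},\ |z_i|\le e^{-b_ih}\text{ for }i\ge1\}\subset M .
\]
The interior of $Z$ contains $K$, by \eqref{size}. Also $Z\cap M^\circ$ is closed in $X$, because $s_0\ne0$ on $Z$. So the path stays in $Z\cap M^\circ$.
\end{proof}

Take for $K$ a small closed ball, and let $A_\infty\ne0$ be a limit of a sequence of the $A_t$. The set $X\setminus\{A_\infty=0\}$ is connected, so it lies in $M^\circ$ by the lemma. We replace $A$ by $AA_\infty$. Then $X=M^\circ$ is the complement of an analytic hypersurface in $M$. On $X$ define $\|x\|$ and $\varphi$ by
\[
\|x\|^2=1+|y|^2+|A(y)|^{-2},\qquad dV=e^{-\varphi}|dy|^2 .
\]
Then $\dd\varphi=\Ric>0$.

\begin{prop}\label{alg}
There is $\e_0>0$ such that $\{\|x\|\le e^{\e_0h}\}\subset\Omega_t$ for large $t$. Moreover $\varphi\le C\log\|x\|+C$, and
\begin{equation}\label{lc}
\int_X\|x\|^{-\gamma}\,dV<\infty\qquad\text{for every }\gamma>0 .
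\end{equation}
\end{prop}
\begin{proof}
Apply Lemma \ref{lift} again, with $K$ the full preimage of a closed ball in $\{A\ne0\}$. Let $\e_1\ll\e$, and call $x\in X$ \emph{$t$-good} if $|y|\le e^{\e_1h}$ and $|A_t(y)|\ge e^{-\e_1h}$ at $x$. The ball contains a point $y_0$ with $|A_t(y_0)|\ge c$. If $x$ is $t$-good, we can join $y(x)$ to $y_0$ within their complex line by a path which avoids the zeros of $A$ and keeps a distance $e^{-C\e_1h}$ from the boundedly many zeros of $A_t$. Lemma \ref{lift} applies to the lift of this path. Thus $x\in\Omega_t(c_K/5)$. Also $\varphi(x)\le Ch$, by \eqref{vol} and the identity $\det(\partial y/\partial\zeta)=J^t/(s_0^t)^{n+1}$.

Now let $\e_0\ll\e_1$ and $\|x\|\le e^{\e_0h}$. Define $t_j$ by $h(t_j)=(1+\theta)^jh$ for $j\ge0$, where $\theta=c_K/(5C_n)$. The ball of radius $e^{-C\e_0h}$ about $y(x)$ lifts to $X$, and on it $\sup|A_{t_j}|\ge e^{-\e_1h/2}$. Consider the discs $\{y(x)+zv:|z|\le1\}$ in this ball. The fraction of vectors $v$ for which the lifted boundary circle contains a point that is not $t_j$-good is at most $Ce^{-ch(t_j)}$. Indeed, apart from such a fraction, $|A_{t_j}(y(x)+v)|\ge e^{-3\e_1h(t_j)/4}$ and the zeros of $z\mapsto A_{t_j}(y(x)+zv)$ have distance at least $e^{-ch(t_j)}$ from the unit circle. Summing over $j$, we find a closed disc $\Sigma\subset X$ centered at $x$ whose boundary is $t_j$-good for every $j$.

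Since $\Sigma$ is compact, it lies in $\Omega_{t_j}$ for large $j$. If $\Sigma\subset\Omega_{t_j}$, then $\Sigma\subset\Omega_{t_j}(c_K/5)$ by the maximum principle, and so $\Sigma\subset\Omega_{t_{j-1}}$ by \eqref{trans}. By descending induction $x\in\Omega_t$. The maximum principle on $\Sigma$ also gives $\varphi(x)\le Ch$. Since $h$ takes all large values, the bound on $\varphi$ follows. Finally $\Vol\{\|x\|\le a\}\le a^{o(1)}$ by \eqref{vol}, which gives \eqref{lc}.
\end{proof}

\begin{prop}\label{approx}
Given $b,L>0$, there is a finite dimensional space $V$ of regular functions on $X$ with the following property. For large $t$, each $\zeta_{t,i}$ differs from an element of $V$ by at most $e^{-Lh}$ on $\Omega_t(b)\cap\{\|x\|\le e^{Lh}\}$.
\end{prop}
\begin{proof}
Let $h(t_j)=(1+jb/(4C_n))h$. By \eqref{trans}, for each fixed $j$ and large $t$,
\[
\Omega_t(b)\subset\{|\zeta_{t_{j+1}}|\le e^{-bh/2}\},\qquad\{|\zeta_{t_{j+1}}|\le e^{-bh/4}\}\subset\Omega_{t_j}.
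\]
So a holomorphic function on $\Omega_{t_j}$ bounded by $e^{Ch}$ is approximated on $\Omega_t(b)$, within $e^{-2Lh}$, by a Taylor polynomial in $\zeta_{t_{j+1}}$ of bounded degree. This polynomial is bounded by $e^{C'h}$ on $\Omega_{t_{j+1}}$.

Let $\pi:X\to\C^n$ be a Noether normalization, and choose $a=e^{C''h}$ with $|\pi|\le a$ on $\{\|x\|\le e^{Lh}\}$. By Proposition \ref{alg}, a bounded number of the above steps replaces $\zeta_{t,i}$ by a function $f$ which is holomorphic and bounded by $e^{Ch}$ on $\{|\pi|\le4a^2\}$. Since $X$ is smooth, its coordinate ring is projective, hence free, over $\C[\pi]$. Write $f=\sum f_k(\pi)e_k$ in a basis. By Cramer's rule and division by the discriminant, the holomorphic functions $f_k$ are bounded by $e^{Ch}$ on the ball of radius $a^2$. Replace them by Taylor polynomials of a large fixed degree.
\end{proof}

\section{Uniformization}

In this section $t$ runs through the positive integers. Limits, the symbol $o(h)$, and the words ``for large $t$'' refer to a fixed free ultrafilter.

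Let $V\subset\cK$ be a vector space of dimension at most $N$ over $\C$, and let $g_t\to g\ne0$ in $V$. We first show that $g_t$ can be exponentially smaller than $g$ only on a set of exponentially small volume, even far out in $X$. The point of the next lemma is that its exponent depends only on $N$.

\begin{lem}\label{haar}
Let $x_1,\dots,x_n\in\cK$ be algebraically independent and let $L>0$. Let $\mu_t$ be the measure $|d\log x_1\wedge\dots\wedge d\log x_n|^2$ restricted to the set where all $|\log|x_i||\le Lh$. Then there is $C$ such that for large $t$ and all $\tau>0$,
\[
\mu_t\{|g_t|\le\tau|g|\}\le Ch^n\tau^{4^{-N}}.
\]
\end{lem}
\begin{proof}
Let $D_i=x_i\partial/\partial x_i$. We claim that for nonconstant $e\in\cK$ there is a finite set $Z\subset\C$ such that, off a proper subvariety,
\begin{equation}\label{crit}
\operatorname{dist}(e,Z)\le C\max_i|D_ie| .
\end{equation}
This is a variant of the finiteness of asymptotic critical values \cite{KOS}. To prove it, take a smooth projective model on which $e$ is a morphism to $\mathbb P^1$, with a simple normal crossing divisor $H$ containing the zeros and poles of the $x_i$. By generic smoothness and further blowing up, we may assume that $H$ contains the fibers over $Z\cup\{\infty\}$, where $Z$ is finite and nonempty, and that elsewhere $e$ is a submersion on every stratum. Then, as sections of $\Omega^1(\log H)$, the form $de/(e-a)$ has no zeros near the fibers over $a\in Z$ and $\infty$, and $de$ has no zeros off the fibers over $Z\cup\{\infty\}$. On the other hand $de=\sum D_ie\,d\log x_i$, and the $d\log x_i$ are bounded sections. This proves \eqref{crit}.

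We use induction on $N$. The total mass of $\mu_t$ is at most $Ch^n$, so we may take $\tau$ small, and the case $N=1$ is clear. Dividing by $g$, assume $g=1$. If $g_t$ is constant there is nothing to prove. Otherwise we can write $V=\C\oplus\C e\oplus V'$ and
\[
g_t=c_t+\e_te+g_t',\qquad c_t\to1,\quad\e_t\to0,\quad g_t'\in V',\quad g_t'/\e_t\to0 .
\]
The maps $(g_t,(x_j)_{j\ne i})$ have bounded degree, so $\int_{|g_t|\le\tau}|D_ig_t|^2d\mu_t\le C\tau^2h^{n-1}$. Hence $|D_ig_t|\le\tau^{1/2}$ on $\{|g_t|\le\tau\}$, off a set of measure $C\tau h^{n-1}$. Next, $D_ig_t/\e_t\to D_ie$ in $D_iV$, which has dimension at most $N-1$. By induction, $|\e_tD_ie|\le\tau^{-1/4}|D_ig_t|$ off a set of the allowed measure.

At the remaining points of $\{|g_t|\le\tau\}$, \eqref{crit} gives $|\e_t(e-a)|\le C\tau^{1/4}$ for some $a\in Z$. So $|c_t+\e_ta+g_t'|\le C\tau^{1/4}$ there. These functions tend to $1$ in $\C\oplus V'$, and a second use of the induction hypothesis completes the proof.
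\end{proof}

\begin{lem}\label{thin}
Given $L,\eta>0$, there is $c>0$ such that for large $t$ the set $\{\|x\|\le e^{Lh},\ |g_t|\le e^{-\eta h}|g|\}$ has measure at most $e^{-ch}$ with respect to $\min(dV,\,e^{Lh}|dy|^2)$.
\end{lem}
\begin{proof}
We use Demailly's approximation of $\varphi$ \cite{D2}. Consider the holomorphic functions on $X$ with $\int|f|^2e^{-m\varphi}\|x\|^{-4n}|dy|^2<\infty$. By Proposition \ref{alg} they have polynomial growth of bounded order. So they are regular and form a finite dimensional space. Let $B=\sum|f_j|^2$ for an orthonormal basis.

Apply the Ohsawa-Takegoshi theorem \cite{OT} successively to the functions $y_i-y_i(x)$. It gives $f$ with $f(x)=1$ and
\[
\int_X|f|^2e^{-m\varphi}\prod_i(1+|y_i-y_i(x)|^2)^{-2}|dy|^2\le Ce^{-m\varphi(x)}.
\]
Hence $B\ge ce^{m\varphi}\|x\|^{-4n}$. By \eqref{lc}, the measure
\[
\nu=B^{-1/m}\|x\|^{-(4n+1)/m}|dy|^2
\]
is finite. On a suitable normal crossing compactification of $X$, its density is locally comparable to $\prod|x_i|^{2a_i}$ in rational coordinates, and finiteness forces $a_i>-1$. Translate the coordinates which do not define the boundary, so that they are units. We see that on $\{\|x\|\le e^{Lh}\}$, $\nu$ is bounded by a constant times a finite sum of measures as in Lemma \ref{haar}. So the set in the lemma has $\nu$-measure $\preceq\exp(-4^{-N}\eta h)$.

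Put $L'=(4n+1)L+1$. Since $Be^{-m\varphi}\|x\|^{-4n}|dy|^2$ is integrable, the part of our set where $B>e^{m\varphi+L'h}$ has measure at most $Ce^{-h}$ for $e^{Lh}|dy|^2$. On the rest, $dV\le e^{2L'h/m}\nu$. Now take $m>2L'4^N/\eta$.
\end{proof}

In the opposite direction, the charts contain sets of large volume just inside their boundaries.

\begin{lem}\label{fat}
Let $q\ge1/c_0$ be an even integer and $0<b<1/(2q)$. There are sets $S_t\subset\Omega_t(b)$ of Lebesgue measure $\succeq e^{-qbh}$ on which $dV\succeq e^{qbh}|d\zeta|^2$.
\end{lem}
\begin{proof}
Let $u=\log(t^{-C}|d\zeta|^2/dV+|\zeta_t|^q)$ on $\Omega_t$. This function is smooth and plurisubharmonic, and $u\le\log2$ for suitable $C$. Let $S_t=\{u<-qbh\}$. We only have to bound its measure from below. On $K_0$ we have $e^u\preceq e^{-h}$, and hence $\int_{K_0}e^{-u}|d\zeta|^2\succeq1$.

Suppose that the measure of $S_t$ is at most $e^{-(qb+\eta)h}$ with $\eta>0$. Let $\chi$ be a cutoff function of $u+qbh$ which is $1$ where $u\le-qbh-1$ and $0$ outside $S_t$. The weight $u+h^{-1}\log(1+e^{u+qbh})$ is plurisubharmonic and differs from $u$ by at most $1$. On the support of $\bar\partial\chi$ its Levi form is at least $ch^{-1}\sqrt{-1}\partial u\wedge\bar\partial u$. By H\"ormander's estimate there is $v$ with $\bar\partial v=\bar\partial\chi$ and
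\[
\int_{\Omega_t}|v|^2e^{-u}|d\zeta|^2\le Che^{-\eta h}.
\]
The holomorphic function $\chi-v$ tends to $0$ in $L^2(\B)$, and $\chi=1$ on $K_0$. So $|v|\ge1/2$ on $K_0$, which contradicts the last estimate.
\end{proof}

For a family $f_t$ of holomorphic functions on $\Omega_t$, put
\[
\deg_bf_t=\lim_th^{-1}\log\sup_{\Omega_t(b)}|f_t|,\qquad\deg f_t=\lim_{b\to0}\deg_bf_t=\sup_{b>0}\deg_bf_t .
\]
Let $\cR$ be the ring of functions in $\cK$ which are holomorphic on $M$. We regard its elements as constant families.

Let $0\ne s\in\cA_m$ and $b\le c_0$. By \eqref{size}, Lemma \ref{elem}(ii) applies to $s^t$ with $a=e^{-bh}$ and $k=m/b$. This has two consequences. First, if $f=s'/s\in\cR$, the sub-mean value inequality for $\log|f|$ gives $\deg f\le m/2$. Second, $|s^t|\ge e^{-Ch}$ on $\Omega_t(b)$ off a set of Lebesgue measure $e^{-2h}$, where $C=C(s,b)$. Apply this to $s_0$, $J$ and $s_0^{\deg A+1}A(y)$. We find that for large $L=L(b)$,
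\begin{equation}\label{typical}
\|x\|\le e^{Lh}\quad\text{and}\quad e^{Lh}|dy|^2\ge e^h|d\zeta|^2
\end{equation}
on $\Omega_t(b)$, off a set of Lebesgue measure $e^{-h}$.

If $0\ne f\in\cR$ vanishes to order $k$ at $p$, then $\deg f\ge c_0k$ by the Schwarz lemma. So $\cR_1=\{f\in\cR:\deg f\le1\}$ is finite dimensional, and nonconstant functions have degree at least $c_0$. Let $\|\cdot\|_0$ be the norm of $L^2(K_0)$.

\begin{prop}\label{key}
Let $f_t=\zeta_{t,i}-v_t$ with $v_t\in\cR_1$. Suppose $\deg f_t\le0$ and $\|f_t\|_0\asymp e^{-dh}$ with $d<\infty$. Then $f_t/\|f_t\|_0$ converges locally uniformly on $M$ to a nonzero function $f\in\cR$, and $\deg f\le d$.
\end{prop}
\begin{proof}
Note that $d\ge0$. Let $b\le c_0$ and $L\ge d+2$. By Proposition \ref{approx}, there are $g_t$ in a fixed finite dimensional space of regular functions on $X$ with
\begin{equation}\label{close}
\big|f_t/\|f_t\|_0-g_t\big|\le e^{-h}\qquad\text{on }\Omega_t(b)\cap\{\|x\|\le e^{Lh}\}.
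\end{equation}
The $g_t$ are bounded on a ball in $K_0\cap X$, so they converge to some $f$, which does not depend on $b$ or $L$. Since $b$ is arbitrary, $f_t/\|f_t\|_0\to f$ locally uniformly on $X$. By the maximum principle the convergence extends across the hypersurface $M\setminus X$. Thus $f\in\cR$ and $\|f\|_0=1$.

Let $\eta>0$ and $k=1+(\deg_{b/2}f-\deg_bf)/b$. Since $\deg f$ is finite, $bk\to0$ as $b\to0$. Choose $b$ so small that $\deg_bf\ge\deg f-\eta$ and $\alpha\eta/k>2qb$. By Lemma \ref{elem}(ii),
\begin{equation}\label{large}
|f|\ge e^{(\deg f-2\eta)h}
\end{equation}
on $\Omega_t(b)$, off a set of Lebesgue measure $e^{-2qbh}$. Now choose $L\ge d+2$ as in \eqref{typical}, and the corresponding $g_t$. By Lemma \ref{fat}, the part of $S_t$ where \eqref{typical} and \eqref{large} hold has measure $\succeq1$ with respect to $\min(dV,e^{Lh}|dy|^2)$. By Lemma \ref{thin}, it contains a point where $|g_t|\ge e^{-\eta h}|f|$. At this point \eqref{close} gives
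\[
e^{(\deg f-3\eta)h}\le|g_t|\preceq e^{dh}.
\]
Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, (c)$\Rightarrow$(a)]
Choose a $\|\cdot\|_0$-orthonormal basis $e_1,\dots,e_l$ of $\cR_1$ adapted to the filtration by degree. Let $d_1\le\dots\le d_l$ be the degrees, and put $d_{l+1}=1$. A nonzero $f\in\cR$ orthogonal to $e_1,\dots,e_{j-1}$ has $\deg f\ge d_j$. Let
\[
a_{ij}(t)=\langle\zeta_{t,i},e_j\rangle_0,\qquad f_{ij}=\zeta_{t,i}-\sum_{k<j}a_{ik}e_k .
\]
We have $\deg f_{i1}\le0$. If $\deg f_{ij}\le0$, then $\|f_{ij}\|_0\preceq e^{-d_jh}$ by Proposition \ref{key}, because the normalized limit is orthogonal to $e_1,\dots,e_{j-1}$. Hence $|a_{ij}|\preceq e^{-d_jh}$ and $\deg f_{i,j+1}\le0$. By induction,
\[
\zeta_{t,i}=\sum_{j=1}^la_{ij}e_j+f_{i,l+1},\qquad|a_{ij}|\preceq e^{-d_jh},\qquad\|f_{i,l+1}\|_0\preceq e^{-h}.
\]
By \eqref{vol}, $|d\zeta_{t,1}\wedge\dots\wedge d\zeta_{t,n}|(p)\asymp e^{-h/2}$. Expanding the wedge product, we find indices $j_1,\dots,j_n$ with
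\[
de_{j_1}\wedge\dots\wedge de_{j_n}(p)\ne0,\qquad d_{j_1}+\dots+d_{j_n}\le\tfrac12 .
\]

We claim that $\Psi=(e_{j_1},\dots,e_{j_n}):M\to\C^n$ is bijective. Let $G_t$ be the map on $\B$ with components $e^{-d_{j_i}h}e_{j_i}\circ\zeta_t^{-1}$. Then $|\det G_t'(0)|\succeq1$, and for every $b>0$ we have $|G_t|\preceq1$ on $\{|z|\le e^{-bh}\}$. By Lemma \ref{elem}(i), $\Psi$ is injective on $\Omega_t(C_nb)$ for large $t$. This set contains a given compact set $K$ if $C_nb\le c_K$. So $\Psi$ is injective. By the same lemma, $\Psi(M)$ contains the polydisc about $\Psi(p)$ with radii $n^{-1}e^{(d_{j_i}-C_nb)h}$. Since $d_{j_i}\ge c_0$, these radii tend to infinity when $C_nb<c_0$. So $\Psi$ is onto.
\end{proof}

\section{Exact K\"ahler forms}

We return to the original metric $g$ and prove that (b) implies (c), with $\delta=1/(2n+1)$. As in \cite{CZ}, the decay comes from a section of the canonical bundle, which we have to twist. The weight is obtained by concentrating Monge-Amp\`ere mass, in the spirit of \cite{D2}.

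\begin{proof}[Proof of Theorem \ref{main}, (b)$\Rightarrow$(c)]
Let $\OB>0$ at $p$, let $K=\overline{B(p,1)}$, and let $N$ be large. Let $\phi$ be the regularized supremum of the $\omega$-plurisubharmonic functions which are at most $N$ on $M$ and at most $0$ on $K$. Then $0\le\phi\le N$, and $\phi=0$ on $B(p,1)$. By \cite[Proposition 3.1]{NT}, $M$ has a smooth exhaustion function with bounded gradient and complex Hessian. A suitable function of it is a competitor which equals $N$ near infinity. So $\phi=N$ outside a compact set.

The functions $P_\sigma\phi$ are $\omega$-plurisubharmonic. By Demailly's regularization it is enough to check this for smooth data which are constant outside a compact set. For such data the lowest eigenvalue of $\beta=\omega+\dd P_\sigma\phi$ satisfies
\begin{equation}\label{eigen2}
(\partial_\sigma-\Delta)\beta_1\ge\sum_{k>1}R_{1\bar1k\bar k}(\beta_k-\beta_1)\ge0 .
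\end{equation}
Its negative part is an $L^2$ subsolution with zero initial value, so it vanishes.

Let $m=\max_KP_1\phi$. Then $P_1\phi-m$ is a competitor, so $P_1\phi\le\phi+m$. Hence $P_j\phi(p)\le jm$ for all integers $j\ge1$. Since $\Delta\phi\ge-n$, we also have $\phi\le C(1+m)$ on $B(p,2)$.

By \cite{BT}, the measure $(\omega+\dd\phi)^n$ vanishes on $\{\phi<N\}\setminus K$, is at most $\omega^n$ on $\{\phi=N\}$, and has the same mass as $\omega^n$ on large compact sets. With the Chern-Levine-Nirenberg inequality this gives
\[
\Vol\{\phi<N\}\le C\int_K(\omega+\dd\phi)^n\le C(1+m)^n .
\]
Since $V(p,r)\ge cr$ for $r\ge1$, we have $\phi=N$ on half of $B(p,r)$ for some integer $r\le C(1+m)^n$. Then $cN\le P_{r^2}\phi(p)\le r^2m$, and so
\begin{equation}\label{mN}
m\ge cN^{1/(2n+1)} .
\end{equation}

Let $\chi_\sigma=P_\sigma\phi/m$. We claim that $\dd\chi_1\ge c\,\omega$ on a fixed neighborhood of $p$ for large $N$. By the Harnack inequality, any sequence $N\to\infty$ has a subsequence along which $\chi_\sigma$ converges smoothly for $\sigma>0$. The limit $\hat\chi_\sigma\ge0$ is a plurisubharmonic solution of the heat equation with $\max_K\hat\chi_1=1$, so $\hat\chi_1(p)>0$. Since $\phi=0$ on $B(p,1)$, the heat kernel bounds give $\hat\chi_\sigma(p)\to0$ as $\sigma\to0$. Thus the nonnegative solution $\Delta\hat\chi=\partial_\sigma\hat\chi$ does not vanish identically for $\sigma<1$, and $\Delta\hat\chi_1(p)>0$. As $\OB>0$ at $p$, \eqref{eigen2} shows that $\dd\hat\chi_1$ has no null vector at $p$. This proves the claim.

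Let $a$ be a large constant. Since $\omega$ is exact, there is a Hermitian holomorphic line bundle $L$ with curvature $(a+1)\omega/m$. Let $G_p$ be a function with a logarithmic pole as in Proposition \ref{contract}, supported near $p$. With the additional weight $a\chi_1+nG_p$, the curvature of $L$ is positive on $M$ and at least $\omega$ near $p$. Since $0\le\chi_1\le N$, H\"ormander's estimate gives a holomorphic section $s$ of $K_M\otimes L$ with
\[
|s(p)|=1,\qquad\int_M|s|^2dV\le Ce^{aN},\qquad\Delta\log|s|^2\ge R-C/m .
\]
By the mean value inequality, $\log|s|^2\le CN$ on $B(p,5N)$. Lemma \ref{green}(i), applied to $CN-\log|s|^2$, now gives
\[
N^2\fint_{B(p,N/2)}R\le C(N+N^2/m).
\]
Together with \eqref{mN}, this proves (c) and completes the proof of Theorem \ref{main}.
\end{proof}

\begin{rem}\label{example}
On $\C^n$ consider $\omega=\dd f(\log|z|^2)$, where $x=f'\in(0,\infty)$ and $f''=x/(1+x)^2$. The radial, mixed and transverse curvature components are
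\[
A=\frac{4-2x}{(1+x)^4},\qquad B=\frac2{(1+x)^3},\qquad C=\frac{4+2x}{(1+x)^2}.
\]
Since $B$, $C$, $A+B$ and $A+C$ are positive, $\OB>0$ and $\Ric>0$; see \cite[\S7]{NZ}. The distance from the origin grows like $x^{3/2}$ and the volume like $x^n$. So the metric is complete, \eqref{decay} holds with $\delta=2/3$, and $V(0,r)$ grows like $r^{2n/3}$. A complete metric of positive bisectional curvature has $V(p,r)\ge cr^n$ \cite{CZ}, so none is uniformly equivalent to this one.
\end{rem}

\begin{thebibliography}{99}

\bibitem{BT} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. \textbf{149} (1982).

\bibitem{BV} S. Bera and K. Verma, \emph{Uniform non-autonomous basins of attraction}, Invent. Math. \textbf{238} (2024).

\bibitem{CT} A. Chau and L.-F. Tam, \emph{On the complex structure of K\"ahler manifolds with nonnegative curvature}, J. Differential Geom. \textbf{73} (2006); arXiv:math/0504422.

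\bibitem{CC} J. Cheeger and T. Colding, \emph{On the structure of spaces with Ricci curvature bounded below. I}, J. Differential Geom. \textbf{46} (1997).

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{CZ} B.-L. Chen and X.-P. Zhu, \emph{Volume growth and curvature decay of positively curved K\"ahler manifolds}, Q. J. Pure Appl. Math. \textbf{1} (2005); arXiv:math/0211374.

\bibitem{Ch} X. X. Chen, \emph{On K\"ahler manifolds with positive orthogonal bisectional curvature}, Adv. Math. \textbf{215} (2007).

\bibitem{DPS} V. Datar, V. P. Pingali and H. Seshadri, \emph{Uniformisation of complete K\"ahler surfaces with positive sectional curvature}, arXiv:2604.11220.

\bibitem{D1} J.-P. Demailly, \emph{Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France \textbf{19} (1985).

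\bibitem{D2} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem{FS} J. E. Forn\ae ss and B. Stens\o nes, \emph{Stable manifolds of holomorphic hyperbolic maps}, Internat. J. Math. \textbf{15} (2004).

\bibitem{Ho} R. Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed 3-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{KOS} K. Kurdyka, P. Orro and S. Simon, \emph{Semialgebraic Sard theorem for generalized critical values}, J. Differential Geom. \textbf{56} (2000).

\bibitem{LT} M.-C. Lee and L.-F. Tam, \emph{K\"ahler manifolds with almost non-negative curvature}, Geom. Topol. \textbf{25} (2021); arXiv:1910.02531.

\bibitem{LY} P. Li and S.-T. Yau, \emph{On the parabolic kernel of the Schr\"odinger operator}, Acta Math. \textbf{156} (1986).

\bibitem{L1} G. Liu, \emph{On the volume growth of K\"ahler manifolds with nonnegative bisectional curvature}, J. Differential Geom. \textbf{102} (2016).

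\bibitem{L2} G. Liu, \emph{On Yau's uniformization conjecture}, Camb. J. Math. \textbf{7} (2019).

\bibitem{M} N. Mok, \emph{An embedding theorem of complete K\"ahler manifolds of positive bisectional curvature onto affine algebraic varieties}, Bull. Soc. Math. France \textbf{112} (1984).

\bibitem{MSY} N. Mok, Y.-T. Siu and S.-T. Yau, \emph{The Poincar\'e-Lelong equation on complete K\"ahler manifolds}, Compositio Math. \textbf{44} (1981).

\bibitem{NST} L. Ni, Y. Shi and L.-F. Tam, \emph{Poisson equation, Poincar\'e-Lelong equation and curvature decay on complete K\"ahler manifolds}, J. Differential Geom. \textbf{57} (2001).

\bibitem{NT} L. Ni and L.-F. Tam, \emph{Poincar\'e-Lelong equation via the Hodge Laplace heat equation}, Compos. Math. \textbf{149} (2013); arXiv:1109.6102.

\bibitem{NZ} L. Ni and F. Zheng, \emph{Comparison and vanishing theorems for K\"ahler manifolds}, Calc. Var. Partial Differential Equations \textbf{57} (2018).

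\bibitem{OT} T. Ohsawa and K. Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987).

\bibitem{O} OpenAI, \emph{Uniformization of complete K\"ahler manifolds with positive bisectional curvature}, preprint, September 2026, github.com/openai/math.

\bibitem{Sh} W.-X. Shi, \emph{Ricci flow and the uniformization on complete noncompact K\"ahler manifolds}, J. Differential Geom. \textbf{45} (1997).

\bibitem{ST} M. Simon and P. Topping, \emph{Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces}, Geom. Topol. \textbf{25} (2021).

\bibitem{TY} G. Tian and S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem{W} B. Wilking, \emph{A Lie algebraic approach to Ricci flow invariant curvature conditions and Harnack inequalities}, J. Reine Angew. Math. \textbf{679} (2013).

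\bibitem{Y} S.-T. Yau, \emph{Open problems in geometry}, in: Chern, a great geometer of the twentieth century, International Press, 1992.

\end{thebibliography}

\end{document}
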